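# The capacity region of the multiple access channel with confidential messages is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Marić, Yates and Spasojević gave inner and outer bounds for the discrete memoryless multiple access channel with confidential messages. They asked whether the outer bound can be strengthened to meet the inner one. We show that it cannot. For one explicit deterministic channel, we achieve a rate pair outside every finite-letter extension of their inner bound, and we show that their outer bound is also loose. We then prove that no computable formula can close the gap: no algorithm approximates the capacity region to within any fixed number of bits. The same construction shows that the sum capacity of the two-user deterministic interference channel is uncomputable.

## 1. The problem and previous results

A multiple access channel with confidential messages (MACC) is a finite memoryless channel $W(y,z|x_1,x_2)$. Two users hold independent uniform messages $M_1,M_2$. User 1 encodes deterministically, user 2 may randomize, and neither uses feedback. The receiver sees $Y^n$ and decodes both messages. User 1 overhears $Z^n$.

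A pair $(R_1,R_2)$ is *achievable* if for every $\epsilon>0$ there is a code of some length $n$ with at least $2^{nR_i}$ messages for user $i$, average error at most $\epsilon$, and
$$H(M_2|X_1^n,Z^n)\ge n(R_2-\epsilon).$$
The capacity region $\mathcal C$ is the closure of the set of achievable pairs. Logarithms are to base 2. A channel is *deterministic* if its outputs are functions of its inputs.

Liu, Marić, Yates and Spasojević [1] proved $\mathcal R_1\subseteq\mathcal C\subseteq\mathcal O$. Here $\mathcal R_1$ is the closure of the union, over laws $p(u)p(v|u)p(x_1|u)p(x_2|v)$, of the regions
$$
\begin{aligned}
R_1&\le I(X_1;Y|U,V),\\
R_2&\le I(V;Y|U,X_1)-I(V;Z|U,X_1),\\
R_1+R_2&\le I(X_1,V;Y|U)-I(V;Z|U,X_1).
\end{aligned}\tag{1}
$$
The outer bound $\mathcal O$ replaces $I(X_1;Y|U,V)$ by $I(X_1;Y|X_2)$, and $I(X_1,V;Y|U)$ by $I(X_1,V;Y)$. Applying (1) to blocks gives further inner bounds $\mathcal R_n=\frac1n\mathcal R_1(W^{\otimes n})$. The paper [1] ends by suggesting that the outer bound might be strengthened to $\mathcal R_1$, and by posing the problem of determining $\mathcal C$.

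Liang and Poor [2] gave an inner bound for a more general model. They found the secrecy capacity region when the eavesdropping user holds only a message common to both users. Inner and outer bounds for further variants appear in [3, 4]. To my knowledge, both questions of [1] have remained open.

For other two-user channels, particular inner bounds are known to be suboptimal: the Han–Kobayashi bound [5] and Marton's bound [6]. Those results leave room for some other computable characterization, in the sense discussed by Körner [7]. Undecidability results are known for network coding with an unbounded number of nodes [8, 9] and for channels with memory [10]. I know of no earlier uncomputability result for the capacity region of a classical memoryless two-user channel.

## 2. New results

**Theorem 1 (both bounds of [1] can be strictly improved).**

(a) For every power of two $\nu$, there is a deterministic MACC with a zero-error, perfectly secret code of length $\nu$ whose rate pair lies in $\mathcal R_n$ only if $\nu$ divides $n$. In particular, a code of length two can beat $\mathcal R_1$.

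(b) There is an explicit deterministic MACC for which $\bigcup_n\mathcal R_n\subsetneq\mathcal C\subsetneq\mathcal O$.

A *finite formula* describes a set
$$\{R:\ G_1(R,p)\le0,\dots,G_l(R,p)\le0\text{ for some }p\}.$$
Here $p$ ranges over distributions on a specified finite product set. Each $G_i$ is a polynomial with rational coefficients in the rates, the entries of $p$, and the entropies of its marginals. This covers the usual finite-letter regions with cardinality bounds, including Markov constraints and time sharing.

Put $\gamma(W)=\max_{\mathcal C}(R_1+3R_2)$.

**Theorem 2 (main theorem).**

(a) From a Turing machine one can compute a deterministic MACC and integers $r_1,r_2$ such that $(r_1,r_2)\in\mathcal C$ if and only if the machine halts.

(b) No algorithm approximates $\gamma(W)$ to within a fixed additive constant for all deterministic MACCs.

(c) Suppose an algorithm lists, for each deterministic MACC, finitely or infinitely many finite formulas that are outer bounds on $\mathcal C$. Then for some channel their intersection is strictly larger than $\mathcal C$. In particular, $\mathcal C$ has no single-letter characterization with computable cardinality bounds.

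**Theorem 3.** From a Turing machine one can compute a deterministic two-user interference channel, with no secrecy constraint, and an integer $r$, such that the sum capacity equals $r$ if the machine halts and is smaller otherwise. Conclusions (b) and (c) of Theorem 2 hold for the sum capacity and capacity region of deterministic interference channels.

These results come from a correspondence between codes and equations in permutations.

Let $\Gamma$ be a finite alphabet with a distinguished letter $J$, and let $e$ be the empty word. A *system* $\Phi$ is a formula built with $\wedge$ and $\vee$, without negation, from atoms $u=w$, where $u,w$ are words over $\Gamma$.

Let $\Omega_n=[n]\times\{0,1\}$. A *model of size $n$* assigns a permutation $\pi_g$ of $\Omega_n$ to each letter, with $\pi_J(i,j)=(i,1-j)$. Set $\pi_e=\mathrm{id}$ and $\pi_{gw}=\pi_g\pi_w$. The atom $u=w$ holds at a point $\omega$ if $\pi_u\omega=\pi_w\omega$.

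Let $\operatorname{def}(n)$ be the least number of points at which $\Phi$ fails, over all models of size $n$. Put $\delta(\Phi)=\inf_n\operatorname{def}(n)/n$.

**Theorem 4.** From a system $\Phi$ one can compute a deterministic MACC $W_\Phi$ and positive integers $r_1,r_2$ such that:

(a) every point of $\mathcal C$ satisfies $R_2\le r_2$ and $R_1+2R_2\le r_1+2r_2$;

(b) $(r_1,r_2)\in\mathcal R_n$ if and only if $\operatorname{def}(n)=0$;

(c) $(r_1,r_2)\in\mathcal C$ if and only if $\delta(\Phi)=0$.

Theorems 1 and 4 need only standard tools. Theorems 2 and 3 also use the undecidability theorem of Bowen, Chapman, Lubotzky and Vidick [11, 12], stated in Section 9.

**The idea.** User 2 sends tables of bits, and user 1 selects an address in each. For an "$A$-table", the addressed entry goes to the eavesdropper and all other entries go to the receiver. For a "$B$-table", the addressed entry goes to both. User 2 can supply the missing entry of an $A$-table by sending the same table as a $B$-table, provided user 1 selects the same address both times.

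We prove that near $(r_1,r_2)$ user 1 is forced to behave this way. Its codewords must approximately repeat symbols along fixed permutations of $\Omega_n$, and the channel forces those permutations to satisfy $\Phi$ at most points.

## 3. The channel

For each letter $g$, add a new letter $\bar g$ and the conjuncts $\bar gg=e$ and $g\bar g=e$ to $\Phi$, and put $\bar{\bar g}=g$. This does not change $\operatorname{def}(n)$. Let $\mathcal W$ consist of $e$, all letters, and all suffixes of words in $\Phi$. Put $k=|\mathcal W|$.

The set of *types* is $\mathcal T=\{1,\dots,|\Gamma|+2\}$. Name the types other than 1 and 2 as $t_g$, for $g\in\Gamma$. The *arcs* are the triples
$$(1,2,e),\qquad (t_g,1,e),\qquad (t_g,2,g)\qquad(g\in\Gamma).$$
Each unordered pair of types occurs in at most one arc.

Form a list $\mathcal L$ of *links* as follows.

- **Pair links.** Include $(t,t',g,w)$ for each arc $(t,t',g)$ and each $w$ with $w,gw\in\mathcal W$. Let $p$ be the number of pair links.
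- **Single links.** For each $t\in\mathcal T$ and $w\in\mathcal W$, include $\mu_t=2p(k+1)^t$ copies of $(t,t,e,w)$.

Set
$$m=2|\mathcal L|,\qquad q=2^{8m+2},\qquad r_1=2|\mathcal T|\log q,\qquad r_2=m(q^2-1).$$

We describe $n$ uses of the channel at once. The channel itself is the case $n=1$. Time slot $i$ carries everything indexed by the two points $(i,0),(i,1)$.

**Input of user 1.** A *port* is an element of $\mathcal T\times\mathcal W\times\Omega_n$. An *array* $s$ assigns a value in $[q]$ to each port. User 1 sends an *admissible* array, meaning that at every point $\omega=(i,j)$:

1. $\Phi$ is true when each atom $u=w$ is read as $s(2,u,\omega)=s(2,w,\omega)$;
2. $s(2,J,(i,j))=s(2,e,(i,1-j))$.

These conditions apply to each slot separately, so they define an ordinary input alphabet. Constant arrays are admissible.

A *vertex* is an element of $\mathcal V=\mathcal T\times\Omega_n$. The *core* of $s$ is
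$$c(s)=(s(t,e,\omega))_{(t,\omega)\in\mathcal V}.$$
It consists of $nr_1$ bits.

A *cell* is a pair $\kappa=(\ell,\omega)\in\mathcal L\times\Omega_n$, so there are $nm$ cells. If $\ell=(t,t',g,w)$, the cell has *anchor* $(t,\omega)$ and two *addresses* in $[q]^2$:
$$a_\kappa(s)=\big(s(t,e,\omega),\,s(t',g,\omega)\big),\qquad b_\kappa(s)=\big(s(t,w,\omega),\,s(t',gw,\omega)\big).$$

**Input of user 2.** For each cell, user 2 sends two tables $A_\kappa,B_\kappa:[q]^2\to\{0,1\}$.

**Outputs.** Define two strings of $nm$ bits,
$$E_s=(A_\kappa(a_\kappa(s)))_\kappa,\qquad T_s=(B_\kappa(b_\kappa(s)))_\kappa.$$
Let $P_s$ be the string of the other $nr_2$ entries of the $A$-tables, listed in order without marking the omitted positions. The outputs are
$$Y=(c(s),P_s,T_s),\qquad Z=(E_s,T_s).$$
From now on we omit the superscript $n$ on inputs and outputs.

## 4. From models to codes

**Proposition 5.** If a model of size $n$ fails at $d$ points, there is a zero-error, perfectly secret code of length $n$ with rates at least $(1-2d/n)(r_1,r_2)$.

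*Proof.* Call a slot *bad* if $\Phi$ fails at one of its points, and *good* otherwise.

User 1's message is a vector $\xi\in[q]^{\mathcal V}$ whose coordinates in bad slots are fixed to 1. In bad slots user 1 sends the all-ones array. In good slots it sends
$$s(t,w,\omega)=\xi(t,\pi_w\omega).$$
This array is admissible because $\Phi$ has no negations, and its core is $\xi$.

For $\ell=(t,t',g,w)$, call the cell $(\ell,\omega)$ *usable* if both $\omega$ and $\omega'=\pi_w^{-1}\omega$ lie in good slots. At most $2md$ cells are unusable. For a usable cell,
$$b_{\ell,\omega'}(s)=\big(\xi(t,\omega),\xi(t',\pi_g\omega)\big)=a_{\ell,\omega}(s).$$

For each usable cell, user 2 takes $q^2-1$ message bits and prepends a zero. It then adds one fresh uniform bit, modulo 2, to all $q^2$ entries. It sends the result as both $A_{\ell,\omega}$ and $B_{\ell,\omega'}$. All other tables are zero.

Thus $T_s$ is a fixed rearrangement of $E_s$. The receiver reads $\xi$ and computes $s$. It then rebuilds every $A$-table from $P_s$ and $T_s$, and recovers user 2's message. Given both messages, the usable entries of $E_s$ are independent uniform bits and the rest are zero. Hence $M_2$ is independent of $(X_1,Z)$. ∎

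## 5. Two information inequalities

An *input law* of length $n$ consists of a random admissible array $S$ and an independent pair $(V,X_2)$. Here $X_2$ is user 2's input and $V$ is any finite random variable. For fixed $s$, the strings $E_s,P_s,T_s$ are functions of $X_2$. Define
$$L(s)=nr_2-I(V;P_s|T_s)+I(V;E_s|T_s),$$
$$\Lambda=\mathbb E L(S),\qquad \Delta=nr_1-H(c(S)).$$
All three quantities are nonnegative. By independence and the chain rule,
$$I(V;Y|S)-I(V;Z|S)=nr_2-\Lambda.\tag{2}$$

For any two arrays $s,s'$, let $\alpha(s,s')$ count the cells with $a_\kappa(s)=a_\kappa(s')$. Let $\beta(s,s')$ count those with $b_\kappa(s)=b_\kappa(s')$. Each $a$-address contains the core value at its anchor, and each vertex anchors at most $m$ cells. Therefore
$$\alpha(s,s')\le m\,\#\{v:c(s)_v=c(s')_v\}.\tag{3}$$

**Lemma 6.** For admissible $s,s'$,
$$2\big(nm-\alpha(s,s')\big)\le H(T_s|T_{s'})+H(T_{s'}|T_s)+L(s)+L(s').\tag{4}$$
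Consequently,
$$\beta(s,s')\le\alpha(s,s')+\tfrac12\big(L(s)+L(s')\big).\tag{5}$$

*Proof.* The $a$-addresses differ in $d=nm-\alpha(s,s')$ cells. Let $G$ and $G'$ be the restrictions of $E_s$ and $E_{s'}$ to these cells. The string $G'$ consists of $d$ of the $nr_2$ bits of $P_s$, so
$$I(V;G'|T_s)\ge I(V;P_s|T_s)-(nr_2-d).$$
Also $I(V;G|T_s)\le I(V;E_s|T_s)$. Subtracting gives the first inequality below, and symmetry gives the second:
$$I(V;G',T_s)-I(V;G,T_s)\ge d-L(s),$$
$$I(V;G,T_{s'})-I(V;G',T_{s'})\ge d-L(s').$$
Add them, and use
$$I(V;G',T_s)-I(V;G',T_{s'})\le H(T_s|T_{s'})$$
together with the symmetric bound for $G$. This proves (4).

The strings $T_s$ and $T_{s'}$ coincide in every cell where the $b$-addresses agree. So each conditional entropy in (4) is at most $nm-\beta(s,s')$, which gives (5). ∎

**Lemma 7.** Every input law satisfies
$$I(S;Y)\le nr_1-\Delta/2+2\Lambda.\tag{6}$$

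*Proof.* We first couple two copies of $S$ so that their cores rarely agree.

Order the vertices, and consider the law of each core coordinate given the preceding ones. Call it *heavy* if some value has probability greater than $1/2$. A heavy law has entropy at most $1+\frac12\log q=\log q-4m$. By the chain rule, the expected number of heavy coordinates is at most $\Delta/(4m)$.

Two laws $\rho,\rho'$ on $[q]$ that are not heavy have a coupling that never agrees. Indeed, Hall's condition for such a coupling reduces to $\rho(x)\le1-\rho'(x)$ for all $x$.

Generate two cores coordinate by coordinate, using such a coupling whenever neither conditional law is heavy. Extend them to two copies $S,S'$ of the array. The expected number of agreeing core coordinates is at most $\Delta/(2m)$. By (3), $\mathbb E\alpha(S,S')\le\Delta/2$.

Now bound the conditional entropies in (4) by unconditional ones, and average over this coupling:
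$$H(T_S|S)\ge nm-\Delta/2-\Lambda.$$
Moreover $H(P_s|T_s)\ge I(V;P_s|T_s)\ge nr_2-L(s)$. Hence
$$H(Y|S)\ge nr_2+nm-\Delta/2-2\Lambda.$$
Subtracting this from $H(Y)\le nr_1-\Delta+nr_2+nm$ proves (6). ∎

## 6. Almost proper colorings depend on one coordinate

The next lemma is a robust form of a theorem of Greenwell and Lovász [13]. It is due in essence to Alon, Dinur, Friedgut and Sudakov [14]. We include a proof, which uses their spectral calculation and a coordinate-splitting argument in the style of [15].

For $\xi$ uniform on $[q]^N$, let $\xi^\circ$ be obtained by replacing every coordinate, independently, with a uniformly chosen *different* value. Then $\xi^\circ$ is also uniform.

**Lemma 8.** Let $q\ge3$, let $f:[q]^N\to[q]$, and put $\eta=\Pr[f(\xi)=f(\xi^\circ)]$. There are a coordinate $v$ and a permutation $\sigma$ of $[q]$ such that
$$\Pr[f(\xi)\ne\sigma(\xi_v)]\le K_q\,\eta,$$
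where $K_q$ depends only on $q$.

*Proof.* Implied constants depend only on $q$. We may assume $\eta$ is sufficiently small.

Let $F(\xi)\in\mathbb R^q$ be the indicator vector of $f(\xi)$. Write $F=\sum_{Q\subseteq[N]}F_Q$ for its orthogonal Efron–Stein decomposition: $F_Q$ depends only on the coordinates in $Q$ and has mean zero in each of them. The weights $\lambda_Q=\mathbb E|F_Q|^2$ sum to 1.

With $\theta=1/(q-1)$ we have $\mathbb E[F_Q(\xi^\circ)|\xi]=(-\theta)^{|Q|}F_Q(\xi)$. Thus
$$\eta=\sum_Q(-\theta)^{|Q|}\lambda_Q=(1+\theta)\Big(\lambda_\emptyset-\frac1q\Big)+\sum_{|Q|\ge2}\big(\theta+(-\theta)^{|Q|}\big)\lambda_Q.$$
Here $\lambda_\emptyset\ge1/q$, and every coefficient in the last sum is at least $\theta-\theta^3>0$. Writing $\lambda_v=\lambda_{\{v\}}$, we get
$$\sum_{|Q|\ge2}\lambda_Q=O(\eta),\qquad \sum_v\lambda_v=1-\frac1q-O(\eta)\ge\frac12.$$

Split the coordinates into a set $Q$ and its complement, and write $\xi=(x,y)$ accordingly. Let $(x',y')$ be an independent copy, and put
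$$D_1=F(x,y)-F(x',y),\qquad D_2=F(x,y)-F(x,y').$$
If both are nonzero, then $F(x,y)-F(x',y)-F(x,y')+F(x',y')$ has a coordinate that is at least 1. All terms of degree at most one cancel in this expression, so its second moment is $O(\eta)$. Hence $\Pr[D_1\ne0,D_2\ne0]=O(\eta)$.

Let $D_1^*,D_2^*$ be the same differences for the degree-one part $\sum_vF_{\{v\}}$. They are independent, and $\mathbb E|D_i-D_i^*|^2=O(\eta)$. Since $|D_i|\in\{0,\sqrt2\}$, the events $\{D_i\ne0\}$ and $\{|D_i^*|>1/2\}$ differ with probability $O(\eta)$. It follows that
$$\Pr[D_1\ne0]\Pr[D_2\ne0]=O(\eta).$$
Also $\Pr[D_1\ne0]=\frac12\mathbb E|D_1|^2\ge\sum_{v\in Q}\lambda_v$, and similarly for $D_2$. So for every $Q$,
$$\Big(\sum_{v\in Q}\lambda_v\Big)\Big(\sum_{v\notin Q}\lambda_v\Big)=O(\eta).$$

If every $\lambda_v$ were below $1/6$, some $Q$ would make both factors at least $1/6$, which is impossible for small $\eta$. So some $\lambda_v\ge1/6$. Taking $Q=\{v\}$ now gives $\mathbb E|F-\mathbb E[F|\xi_v]|^2=O(\eta)$.

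Let $\sigma(x)$ be a most likely value of $f$ given $\xi_v=x$. Then
$$\Pr[f\ne\sigma(\xi_v)]\le\mathbb E\Big[1-\sum_y\Pr[f=y|\xi_v]^2\Big]=\mathbb E|F-\mathbb E[F|\xi_v]|^2=O(\eta).$$
Consequently $\Pr[\sigma(\xi_v)=\sigma(\xi_v^\circ)]=O(\eta)$. A noninjective $\sigma$ would make this probability at least $2/(q(q-1))$. So $\sigma$ is a permutation. ∎

## 7. From codes to models

**Proposition 9.** There is a constant $K_\Phi$ such that every input law, of every length $n$, satisfies
$$\frac{\operatorname{def}(n)}n\le K_\Phi\sqrt{\frac{\Delta+\Lambda}{n}}.$$

*Proof.* Put $\varepsilon=\sqrt{(\Delta+\Lambda)/n}$. Since $\operatorname{def}(n)\le2n$, we may assume $\varepsilon\le1$. Implied constants depend only on $\Phi$.

**Step 1: index arrays by a uniform vector.** We use Marton's transportation inequality [16]: a random vector in $[q]^N$ with entropy $N\log q-\Delta$ can be coupled to a uniform vector at expected Hamming distance at most $\sqrt{N\Delta}$. (Couple the coordinates successively, then apply Pinsker's inequality and Cauchy–Schwarz.) Apply this to $c(S)$, with $N=|\mathcal V|$.

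For each $\xi\in[q]^{\mathcal V}$, choose an admissible array $s^\xi$ that minimizes $d_H(c(s),\xi)+L(s)$. Comparing with the coupled array $S$ shows that, for uniform $\xi$,
$$\mathbb E\big[d_H(c(s^\xi),\xi)+L(s^\xi)\big]\le\sqrt{N\Delta}+\Lambda=O(\varepsilon n).\tag{7}$$
By (5), **every** coupling of two uniform vectors $\xi,\xi'$ satisfies
$$\mathbb E\beta(s^\xi,s^{\xi'})\le\mathbb E\alpha(s^\xi,s^{\xi'})+O(\varepsilon n).\tag{8}$$

**Step 2: each port copies one vertex.** Take $\xi'=\xi^\circ$. These two vectors differ everywhere, so (3) and (7) give $\mathbb E\alpha=O(\varepsilon n)$. By (8), $\mathbb E\beta=O(\varepsilon n)$.

For each port $\rho$ there is a separate single cell whose $b$-address is $(s(\rho),s(\rho))$. Therefore
$$\sum_\rho\Pr[s^\xi(\rho)=s^{\xi^\circ}(\rho)]=O(\varepsilon n).$$
Apply Lemma 8 to each function $\xi\mapsto s^\xi(\rho)$. It gives a vertex $\operatorname{pt}(\rho)$, to which we say $\rho$ *points*, and a permutation $\sigma_\rho$. For the ports $\rho=(t,e,\omega)$, use instead $\operatorname{pt}(\rho)=(t,\omega)$ and $\sigma_\rho=\mathrm{id}$. Their total error is bounded by (7).

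The *ideal array* $\tilde s^\xi(\rho)=\sigma_\rho(\xi_{\operatorname{pt}(\rho)})$ need not be admissible, but it satisfies
$$\mathbb E\,d_H(s^\xi,\tilde s^\xi)=O(\varepsilon n).\tag{9}$$

**Step 3: a counting inequality.** Each address of a cell reads two ports, possibly equal. The *$a$-edge* of the cell is the set of vertices to which the ports of its $a$-address point. Define the *$b$-edge* likewise. The $a$-edge always contains the anchor.

For $Q\subseteq\mathcal V$, let $N_a(Q)$ count the cells whose $a$-edge lies inside $Q$, and define $N_b(Q)$ likewise.

Let $\xi'=\xi$ on $Q$ and $\xi'=\xi+1\pmod q$ off $Q$. The two ideal arrays agree exactly at the ports that point into $Q$. Their counts $\alpha,\beta$ are therefore $N_a(Q),N_b(Q)$. Changing one port changes these counts by $O(1)$. So (8) and (9) give, uniformly in $Q$,
$$N_b(Q)\le N_a(Q)+O(\varepsilon n).\tag{10}$$

**Step 4: most ports point to their own type.** For a vertex $v$, put
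$$\operatorname{load}(v)=\sum_{\rho:\operatorname{pt}(\rho)=v}\mu_{\operatorname{type}(\rho)},\qquad \operatorname{cap}(v)=k\mu_{\operatorname{type}(v)}.$$
These count the single cells with $b$-edge $\{v\}$ and with $a$-edge $\{v\}$, respectively. In particular, they have the same total over $\mathcal V$.

Each vertex anchors at most $p$ pair cells, so (10) implies
$$\sum_{v\in Q}\big(\operatorname{load}(v)-\operatorname{cap}(v)-p\big)\le O(\varepsilon n).$$
Take $Q=\{v:\operatorname{load}(v)>\operatorname{cap}(v)\}$. Both quantities are multiples of $2p$, so each summand is at least half of $\operatorname{load}(v)-\operatorname{cap}(v)$. Since the totals agree,
$$\sum_v|\operatorname{load}(v)-\operatorname{cap}(v)|=O(\varepsilon n).\tag{11}$$

Call $v$ *balanced* if $\operatorname{load}(v)=\operatorname{cap}(v)$. By (11), there are $O(\varepsilon n)$ unbalanced vertices, and their total load is $O(\varepsilon n)$. So only $O(\varepsilon n)$ ports point to them.

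If a port of type $t$ points to a balanced vertex of type $t'$, then $\mu_t\le k\mu_{t'}$, and hence $t\le t'$. On the other hand,
$$\sum_\rho\mu_{\operatorname{type}(\rho)}\big(\operatorname{type}(\operatorname{pt}(\rho))-\operatorname{type}(\rho)\big)=\sum_v\operatorname{type}(v)\big(\operatorname{load}(v)-\operatorname{cap}(v)\big)=O(\varepsilon n).$$
The terms on the left are bounded integers, and only $O(\varepsilon n)$ are negative. So only $O(\varepsilon n)$ are positive.

Call a point $\omega$ *regular* if each of its ports points to a balanced vertex of that port's type. We have shown that all but $O(\varepsilon n)$ points are regular.

**Step 5: the pointers compose.** By (11), single cells contribute equally to the two sides of (10), up to $O(\varepsilon n)$. So (10) remains true when we count only pair cells at regular points.

The $a$-edges and $b$-edges of these cells form multigraphs $G_a$ and $G_b$ on $\mathcal V$. They have no loops, because the two types in an arc differ. They have degree $O(1)$, because only $O(1)$ ports point to a balanced vertex.

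Suppose $h$ edges of $G_b$, counted with multiplicity, are not edges of $G_a$. Since degrees are bounded, we can greedily choose a constant fraction of them that are pairwise disjoint and not joined to each other by any edge of $G_a$. Their union $Q$ contains no edge of $G_a$. Applying (10) to $Q$ gives $h=O(\varepsilon n)$.

Let $\varphi^t_w(\omega)\in\Omega_n$ be the second coordinate of $\operatorname{pt}(t,w,\omega)$. Thus $\varphi^t_e=\mathrm{id}$. At a regular point $\omega$, the pair link $(t,t',g,w)$ has $b$-edge
$$\{(t,\varphi^t_w(\omega)),\ (t',\varphi^{t'}_{gw}(\omega))\}.$$
The two types determine the arc. So if this edge belongs to $G_a$, it equals $\{(t,\omega'),(t',\varphi^{t'}_g(\omega'))\}$ for some $\omega'$. Hence, at all but $O(\varepsilon n)$ points, every pair link satisfies
$$\varphi^{t'}_{gw}(\omega)=\varphi^{t'}_g(\varphi^t_w(\omega)).$$

At such points, the arcs $(1,2,e)$ and $(t_g,1,e)$ give $\varphi^2_w(\omega)=\varphi^1_w(\omega)=\varphi^{t_g}_w(\omega)$. Write $\varphi_w=\varphi^2_w$. The arc $(t_g,2,g)$ then gives
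$$\varphi_{gw}(\omega)=\varphi_g(\varphi_w(\omega))\qquad(g\in\Gamma,\ gw\in\mathcal W).\tag{12}$$

**Step 6: the pointers satisfy $\Phi$.** By (9), in all but $O(\varepsilon n)$ slots, $s^\xi$ and $\tilde s^\xi$ agree on the whole slot with probability at least $1/2$. Fix such a slot $i$.

Two ports that point to different vertices have equal ideal values with probability $1/q$. Among the $2k$ ports of type 2 in the slot, the probability of any such coincidence is at most $2k^2/q<1/2$. So for some $\xi$, the ideal array is admissible in this slot, and its type-2 ports there have equal values only when they point to the same vertex.

Since $\Phi$ has no negations, it holds at both points of the slot when each atom $u=w$ is read as $\varphi_u(\omega)=\varphi_w(\omega)$. The second admissibility condition gives $\varphi_J(i,j)=(i,1-j)$.

**Step 7: correct to permutations.** The conjunct $\bar gg=e$ and (12) give $\varphi_{\bar g}(\varphi_g(\omega))=\omega$ outside $O(\varepsilon n)$ points. So $\varphi_g$ is injective outside those points, and agrees there with a permutation $\pi_g$. By Step 6, we may take $\pi_J$ to be the required flip.

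We claim that each $w\in\mathcal W$ has $\pi_w=\varphi_w$ outside $O(\varepsilon n)$ points. This follows by induction on length from
$$\pi_{gw}\omega=\pi_g(\pi_w\omega)=\varphi_g(\pi_w\omega)=\varphi_g(\varphi_w(\omega))=\varphi_{gw}(\omega).$$
Each equality fails at only $O(\varepsilon n)$ points. For the second one, this uses that $\pi_w$ is a bijection.

By Step 6, the model $\pi$ satisfies $\Phi$ at all but $O(\varepsilon n)$ points. ∎

## 8. Proofs of Theorems 4 and 1

**Proof of Theorem 4.** Let $(R_1,R_2)$ be achievable. Take a code with parameter $\epsilon$, and put $S=X_1$ and $V=M_2$. Fano's inequality and the secrecy condition give
$$nR_1\le I(S;Y)+n\epsilon',\qquad nR_2\le I(V;Y|S)-I(V;Z|S)+n\epsilon',$$
where $\epsilon'\to0$ as $\epsilon\to0$. By (2) and (6),
$$R_1\le r_1+\frac{2\Lambda-\Delta/2}{n}+\epsilon',\qquad R_2\le r_2-\frac\Lambda n+\epsilon'.$$
This proves (a). It also gives
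$$R_1+3R_2\le r_1+3r_2-\frac{\Delta/2+\Lambda}{n}+4\epsilon'.$$
Proposition 9 now yields
$$\gamma(W_\Phi)\le r_1+3r_2-\frac{\delta(\Phi)^2}{2K_\Phi^2}.\tag{13}$$
Thus $(r_1,r_2)\in\mathcal C$ implies $\delta(\Phi)=0$. Proposition 5 gives the reverse implication, which proves (c).

For (b), suppose first that $\operatorname{def}(n)=0$. Insert the code of Proposition 5 into (1), with $U$ constant and $V=M_2$. This shows $(r_1,r_2)\in\mathcal R_n$.

Conversely, consider any law used to define $\mathcal R_n$. Conditioning on $U=u$ gives an input law, with parameters $\Delta_u,\Lambda_u$. Add twice the second inequality of (1) to the third, and apply (2) and (6):
$$n(R_1+3R_2)\le n(r_1+3r_2)-\mathbb E[\Delta_U/2+\Lambda_U].$$
So if $(r_1,r_2)\in\mathcal R_n$, there are input laws of this fixed length $n$ with $\Delta+\Lambda$ arbitrarily small. Proposition 9 gives $\operatorname{def}(n)=0$. ∎

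**Proof of Theorem 1(a).** Take the system $g^\nu=J$. If it holds everywhere, each cycle length of $\pi_g$ divides $2\nu$ but not $\nu$. Since $\nu$ is a power of two, every cycle has length $2\nu$, and so $\nu\mid n$.

Conversely, the $\nu$-th power of a $2\nu$-cycle on $\Omega_\nu$ is conjugate to the flip. Hence $\operatorname{def}(\nu)=0$. Now apply Proposition 5 and Theorem 4(b). ∎

**Proof of Theorem 1(b).** We use a standard consequence of the Baumslag–Solitar relation. Take
$$\Phi=(fg=ggf)\wedge(hgg=ggh)\wedge(gh=Jhg).$$
Suppose a model satisfies $\Phi$ everywhere. Then $\pi_g$ is conjugate to $\pi_g^2$, so it has odd order and is a power of $\pi_g^2$. Thus $\pi_h$ commutes with $\pi_g$. This forces $\pi_J=\mathrm{id}$, a contradiction. So $\operatorname{def}(n)>0$ for every $n$.

For even $n$, identify $[n]$ with $\mathbb Z_n$ and set
$$\pi_g(i,j)=(i+1,j),\qquad \pi_h(i,j)=(i,\ j+i\bmod2),$$
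$$\pi_f(i,j)=\begin{cases}(2i,j),&0\le i<n/2,\\(2i+1,j),&n/2\le i<n.\end{cases}$$
The last two atoms hold everywhere, and the first holds unless $i\in\{n/2-1,n-1\}$. Hence $\operatorname{def}(n)\le4$ for even $n$, and $\delta(\Phi)=0$. By Theorem 4, $(r_1,r_2)$ lies in $\mathcal C$ but in no $\mathcal R_n$.

It remains to find a point of $\mathcal O\setminus\mathcal C$. Consider one channel use, with $X_2$ uniform. Choose $S$ independently of $X_2$ as follows:

- The core is uniform.
- Set $S(2,w,\omega)=S(2,e,\omega)$ for $w\ne J$, and set $S(2,J,\omega)$ by the second admissibility condition.
- All remaining ports are independent and uniform.

This array is admissible, because the one-letter word $J$ is not a side of any atom.

Take $U=(S,Z)$ and $V=(U,X_2)$. The required factorization holds because $X_1=S$ is a function of $U$, $X_2$ is a function of $V$, and the channel is deterministic. We have
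$$I(V;Z|U,X_1)=0,\qquad I(V;Y|U,X_1)=r_2,\qquad I(X_1,V;Y)=r_1+r_2+m.$$
Moreover,
$$I(X_1;Y|X_2)\ge r_1+H(T_S|c(S),X_2)>r_1,$$
since some uniform $B$-table is read at a nonconstant address independent of the core. So $(r_1+\eta,r_2)\in\mathcal O$ for some $\eta>0$. Theorem 4(a) excludes this point from $\mathcal C$. ∎

## 9. Uncomputability

A *subgroup test* [11] consists of a finitely generated free group $F(\Sigma)$, finitely many *challenges* $(K_i,D_i)$, and a rational probability distribution on the challenges. Each $K_i\subseteq F(\Sigma)$ is finite, and $D_i$ maps subsets of $K_i$ to $\{0,1\}$.

Given an action of $F(\Sigma)$ on a finite set, a point $x$ *passes* challenge $i$ if $D_i(K_i\cap\operatorname{Stab}(x))=1$. The *sofic value* is the supremum, over finite actions, of the probability that a uniform point passes a random challenge.

**Theorem (Bowen–Chapman–Lubotzky–Vidick [11]; Bowen–Chapman–Vidick [12]).** *From a Turing machine one can compute a subgroup test whose sofic value is 1 if the machine halts, and is strictly less than 1 otherwise.*

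This is Theorem 1.1 of [12], a strengthening of $\mathrm{MIP}^*=\mathrm{RE}$ [17], composed with the translation from tailored games to subgroup tests that is the second main result of [11].

A subgroup test can require a word *not* to fix a point. We remove these negations using $J$. A similar sign flip appears in [11, 12].

**Lemma 10.** From a subgroup test one can compute a system $\Phi$ such that $\delta(\Phi)=0$ if and only if the sofic value is 1.

*Proof.* Discard challenges of probability zero. Let $\mathcal K=\bigcup_iK_i$, and let $\mathcal P$ be the family of sets $P\subseteq\mathcal K$ with $D_i(P\cap K_i)=1$ for all $i$. Call $x$ *accepted* if $\mathcal K\cap\operatorname{Stab}(x)\in\mathcal P$. The sofic value is 1 exactly when finite actions can make the fraction of accepted points arbitrarily close to 1.

Use the letter $J$, letters $g,\bar g$ for $g\in\Sigma$, and letters $f_{w,i}$ for $w\in\mathcal K$ and $i\in\{1,2,3\}$. Write the elements of $\mathcal K$ as words, with $\bar g$ standing for $g^{-1}$. Define
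$$\Phi=\bigwedge_{g\in\Sigma}(\bar gg=e)\ \wedge\ \bigvee_{P\in\mathcal P}\Big[\bigwedge_{w\in P}(w=e)\ \wedge\bigwedge_{w\in\mathcal K\setminus P}\ \bigvee_{i=1}^3(f_{w,i}w=Jf_{w,i})\Big].$$
An empty conjunction means $e=e$, and an empty disjunction means $J=e$.

Given an action on $[n]$, let it act on the first coordinate of $\Omega_n$. For each $w\in\mathcal K$, the directed edges $(\omega,\pi_w\omega)$ with $\pi_w\omega\ne\omega$ form disjoint cycles. They can therefore be split into three matchings. Choose $\pi_{f_{w,i}}$ to map the pairs of the $i$-th matching onto distinct orbits of the flip. Then $\Phi$ holds at both points above every accepted point. So sofic value 1 implies $\delta(\Phi)=0$.

Conversely, suppose a model fails at $d$ points. Each $\pi_{\bar g}$ agrees with $\pi_g^{-1}$ outside $d$ points. Replacing it by $\pi_g^{-1}$ gives an action of $F(\Sigma)$ on $\Omega_n$, and a model that fails at $O(d)$ points.

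If $f_{w,i}w=Jf_{w,i}$ holds at $\omega$, then $w$ does not fix $\omega$, because the flip has no fixed point. So every point satisfying $\Phi$ is accepted. Hence $\delta(\Phi)=0$ implies sofic value 1. ∎

**Proof of Theorem 2.** Part (a) follows from the cited theorem, Lemma 10 and Theorem 4(c).

For (b), note that $\gamma(W^{\otimes l})=l\gamma(W)$. Indeed, a code for $W^{\otimes l}$ is a code for $W$ of $l$ times the length, and $l$ independent copies of a code for $W$ form a code for $W^{\otimes l}$. So an algorithm with fixed additive error would compute $\gamma(W)$ to any precision.

By (13) and part (a), $\gamma(W_\Phi)<r_1+3r_2$ exactly when the machine does not halt. Computing to increasing precision would eventually detect this strict inequality. The nonhalting machines would then be recursively enumerable, which is false.

For (c), a rational point $R$ is outside the set described by a finite formula exactly when
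$$\min_p\max_iG_i(R,p)>0.$$
The function being minimized has a computable modulus of continuity on the simplex. So when this inequality holds, a sufficiently fine grid verifies it.

If the listed outer bounds always intersected in $\mathcal C$, we could run these searches in parallel at $R=(r_1,r_2)$. This would again enumerate the nonhalting machines. ∎

**Proof of Theorem 3.** Keep the inputs of $W_\Phi$, and give user 1 an additional input $G$ consisting of one bit per cell. Receiver $i$ must decode $M_i$ from
$$Y_1=(c(s),\ G\oplus E_s,\ T_s),\qquad Y_2=(s,\ P_s,\ T_s).$$
Put $r=r_1+r_2+2m$.

Use the code of Proposition 5, treating $G$ and user 2's random bits as extra message bits. Receiver 1 reads $\xi$, recovers $E_s$ from $T_s$, and so recovers $G$. Receiver 2 rebuilds all the $A$-tables. Hence $(r_1+m,r_2+m)$ is in the capacity region whenever $\delta(\Phi)=0$.

For the converse, take any independent inputs $X_1=(S,G)$ and $X_2$ of length $n$, and set $V=X_2$. Then
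$$I(X_1;Y_1)\le nr_1-\Delta+2nm-H(E_S,T_S|S),$$
$$I(X_2;Y_2)=H(P_S,T_S|S).$$
For this choice of $V$ we have $H(P_S,T_S|S)-H(E_S,T_S|S)=nr_2-\Lambda$. Therefore
$$I(X_1;Y_1)+I(X_2;Y_2)\le nr-\Delta-\Lambda.$$
By Fano's inequality and Proposition 9, the sum capacity is at most $r-\delta(\Phi)^2/K_\Phi^2$.

So the sum capacity equals $r$ exactly when $\delta(\Phi)=0$, and is smaller otherwise. The cited theorem and Lemma 10 complete the reduction. The remaining claims follow as in Theorem 2, using the point $(r_1+m,r_2+m)$. ∎

## 10. Scope

The codes above have zero error and perfect secrecy, while the converses assume only vanishing average error and weak secrecy. The results therefore hold for every intermediate criterion, including strong secrecy. The converses also allow user 1 to randomize.

The alphabets are finite but very large. The theorems do not preclude capacity formulas for restricted classes, such as binary or Gaussian channels. Nor do they exclude descriptions with unbounded auxiliary alphabets, such as Li's first-order characterizations [18]. They show that no such description can be evaluated by an algorithm in general.
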